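\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{OP}{Open Problem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Phase diagram of the discrete Gaussian chain]{The phase diagram of the discrete Gaussian chain via a singular conformal welding}
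\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the integer-valued Gaussian chain with couplings $J(r)\sim c_Jr^{-\alpha}$. For $\alpha\in[2,3)$, particular couplings and high temperature, Garban proved that it has the same scaling limit as the real-valued chain: the integers are invisible. We find the range of this phenomenon, for arbitrary couplings.

For $\alpha\in(2,3]$ the integers are invisible at every temperature, and for $\alpha>3$ they never are. For $\alpha=2$ there is a sharp transition at $\beta_c=1/c_J$, whatever the short-range couplings. The integers are invisible for $\beta<\beta_c$ and the chain is localised for $\beta>\beta_c$. At $\beta_c$, under a summability condition satisfied by $J(r)=r^{-2}$, the chain is delocalised and the integers are visible.

The proof for $\alpha=2$ compares the chain with a free-fermion model living on two half-planes glued by an almost singular homeomorphism.
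\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context.}
Fix $\beta>0$ and couplings $J(r)\ge0$ with
\[
J(r)\sim c_J\,r^{-\alpha}\quad(r\to\infty),\qquad c_J>0,\quad\alpha\ge2.
\]
The \textbf{discrete Gaussian chain} on $\Lambda_n=\{-n,\dots,n\}$ is the random function $\Psi_n:\Z\to\Z$, vanishing outside $\Lambda_n$, with
\begin{equation}\label{e.model}
\PP[\Psi_n=h]\propto\exp\Big(-\beta\sum_{i<j}J(j-i)(h_i-h_j)^2\Big).
\end{equation}
The \textbf{Gaussian chain} $\varphi_n$ is the real-valued field with the same density. The following was known.
\begin{itemize}
\item For $\alpha=2$, Kjaer and Hilhorst \cite{KH} found a duality, which gives logarithmic fluctuations for $J(r)=1/(r^2-\frac14)$ and $\beta=1$. Fr\"ohlich and Zegarlinski \cite{FZ} proved localisation for large $\beta$.
\item Garban \cite{Gar} proved that $\Psi_n$ and $\varphi_n$ have the same scaling limit when $\alpha\in[2,3)$, $\beta$ is small and $J$ is the hitting distribution of a suitable planar Bessel walk. He named this the \emph{invisibility of the integers}.
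\item For $\alpha>2$, delocalisation at all temperatures was proved in \cite{CvELR}. Coquille, Dario and Le Ny \cite{CDL} then showed that $\Var\Psi_n(0)$ and $\Var\varphi_n(0)$ are comparable up to constants depending on $\beta$. See \cite{CDFL} for a recent account and for the chain in a random field.
\end{itemize}

Three questions were left open in \cite[Open Problems 3, 4 and 6]{Gar}. Does invisibility hold at all temperatures for $\alpha\in(2,3)$? What happens at $\alpha=3$? For $\alpha=2$, does it hold up to the critical temperature, with an intermediate behaviour at the critical point, as predicted by Slurink and Hilhorst \cite{SH}?

The transition at $\alpha=2$ is a lattice version of the Schmid--Bulgadaev transition \cite{Sch,Bul}, whose location is predicted to depend only on the tail of the interaction. See \cite{PBM} for recent numerical evidence. We answer the three questions and prove this prediction for the chain \eqref{e.model}.

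\subsection{Main results.}
For $\alpha\in[2,3]$ and $f\in C([-1,1])$, set
\begin{equation}\label{e.V}
V_\alpha(f)=\sup_{h\in C_c^\infty(-1,1)}\Big\{2\int fh-\int_\R|k|^{\alpha-1}|\hat h(k)|^2\frac{dk}{2\pi}\Big\}.
\end{equation}
Let $B^\alpha$ be the centred Gaussian field on $[-1,1]$ with $\Var\int fB^\alpha=V_\alpha(f)$. For $\alpha<3$ it is the Dirichlet fractional Brownian motion of Hurst index $\frac{\alpha-2}2$ that appears in \cite{Gar}, which is log-correlated for $\alpha=2$. For $\alpha=3$ it is the standard Brownian bridge. The normalisation is
\[
v_n=\frac{n^{\alpha-2}}{4\beta c_J\int_0^\infty(1-\cos u)u^{-\alpha}\,du}\quad(2\le\alpha<3),
\qquad v_n=\frac n{2\beta c_J\log n}\quad(\alpha=3).
\]

\begin{theorem}\label{th.2}
Let $\alpha=2$ and $\beta_c=1/c_J$.
\begin{enumerate}
\item If $\beta<\beta_c$, the integers are invisible. For every $f\in C([-1,1])$,
\[
\frac1n\sum_{x\in\Lambda_n}f(x/n)\Psi_n(x)\ \overset{(d)}\longrightarrow\ \mathcal N\Big(0,\frac{V_2(f)}{2\pi\beta c_J}\Big),
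\]
exactly as for $\varphi_n$. Moreover $\Var\Psi_n(0)\sim\Var\varphi_n(0)\sim\frac{\log n}{2\pi^2\beta c_J}$.
\item If $\beta>\beta_c$, the chain is localised: $\sup_{n,x}\Var\Psi_n(x)<\infty$.
\item If $\beta=\beta_c$ and $\sum_rr^2|J(r)-c_Jr^{-2}|<\infty$, then
\[
0<\liminf_{n\to\infty}\frac{\Var\Psi_n(0)}{\Var\varphi_n(0)}\le\limsup_{n\to\infty}\frac{\Var\Psi_n(0)}{\Var\varphi_n(0)}<1.
\]
\end{enumerate}
\end{theorem}

In particular $\beta_c=1$ for $J(r)=r^{-2}$, and all three items apply to these couplings.

\begin{theorem}\label{th.3}
Let $\alpha\in(2,3]$. For every $\beta>0$, the linear interpolation of $t\mapsto v_n^{-1/2}\Psi_n(nt)$ converges in law in $C([-1,1])$ to $B^\alpha$. The same holds for $\varphi_n$, and $\Var\Psi_n(0)\sim\Var\varphi_n(0)$.
\end{theorem}

Theorem \ref{th.3} comes from a two-sided estimate on the effect of the integers. We write $\nabla h(x)=h(x)-h(x-1)$ and $\|\cdot\|$ for the norm of $\ell^2(\Z)$.

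\begin{theorem}\label{th.sharp}
Let $\alpha>2$ and $\beta>0$. There are $c,C>0$ such that for all $n$ and all $f\in\R^{\Lambda_n}$, with $h(x)=\Cov(\varphi_n(x),\ip f{\varphi_n})$,
\[
c\|\nabla h\|^2\le\Var\ip f{\varphi_n}-\Var\ip f{\Psi_n}\le C\|\nabla h\|^2.
\]
If $\alpha>3$, there is $c'>0$ with $\Var\ip f{\Psi_n}\le(1-c')\Var\ip f{\varphi_n}$ for all $n$ and $f$.
\end{theorem}

\subsection{Idea of proof.}
We do not use the Coulomb gas expansion on which \cite{Gar} relies. The duality of \cite{KH} exchanges $\alpha$ with $4-\alpha$ for $\alpha\in[2,3)$, and it exchanges $\beta/\beta_c$ with $\beta_c/\beta$ for $\alpha=2$. The integers are invisible when the dual chain has small fluctuations. We therefore need upper bounds on variances, and by the inequality of Regev and Stephens-Davidowitz \cite{RSD} we may prove them for any softer model.

For $\alpha>2$ we use a hierarchical model in the manner of Dyson \cite{Dys}. For $\alpha=2$ there are three steps.
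\begin{enumerate}
\item Condition the planar Gaussian free field to be an integer constant on each of finitely many slits. At one temperature, the covariance of this field is the square of a Szeg\H o kernel, by an identity of Hejhal \cite{Hej} and Fay \cite{Fay}. For equally spaced slits on a line this temperature corresponds to $\beta_c$. This is a rigorous counterpart of the free-fermion boundary theory of \cite{CKLM,PT}.
\item Cut the plane along the line and glue it back by a homeomorphism $\chi$. The model remains solvable. If $\chi$ is quasisymmetric with constant close to $1$, the energy changes by a factor close to $1$. The new model is then softer than the chain at a given $\beta>\beta_c$.
\item Such a $\chi$ can be almost singular. We show that this forces the heights to be almost constant along the line.
\end{enumerate}
The last step is inspired by the theorems of Browder--Wermer \cite{BW} and Bishop--Carleson--Garnett--Jones \cite{BCGJ} on curves whose two harmonic measures are mutually singular. We need a quantitative statement, and we obtain it with exponential weights in the style of Combes and Thomas.

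\section{Preliminaries}

\subsection{Integer Gaussians and correlation inequalities.}
We identify a positive definite form $A$ on $\R^d$ with its matrix. Let $\PP_A$ be the law on $\Z^d$ with weights $e^{-\pi A(x)}$. The next lemma is Poisson summation together with results of \cite{RSD}. We recall the short proofs.

\begin{lemma}\label{l.RSD}
Let $X=\ip fx$ with $f\in\R^d$.
\begin{enumerate}
\item[(i)] $2\pi\Var_A\ip{Ah}x+2\pi\Var_{A^{-1}}\ip hx=A(h)$ for all $h\in\R^d$.
\item[(ii)] $e^{\frac12\Var_AX}\le\E_Ae^X\le e^{A^{-1}(f)/4\pi}$ and $\E_A\cos X\ge e^{-\frac12\Var_AX}$.
\item[(iii)] $\Var_AX$ is non-increasing in $A$, and $\E_A\cos X$ is non-decreasing in $A$.
\item[(iv)] If $T$ is an integer matrix, $Q$ is positive definite and $Q(Tx)\le A(x)$ for all real $x$, then $\Var_A\ip g{Tx}\le\Var_Q\ip gy$ for all $g$, where $y\sim\PP_Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Poisson summation gives $\E_Ae^{2\pi\ip{Ah}x}=e^{\pi A(h)}\E_{A^{-1}}\cos(2\pi\ip hx)$. This yields (i), the upper bound in (ii), and $\E_A\cos X>0$.

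Let $x,x'$ be independent with law $\PP_A$, and put $y=x+x'$, $y'=x-x'$. Given their common class modulo $2$, the vectors $y,y'$ are i.i.d.\ and symmetric. Hence $\E[Z(y)Z(y')]\ge(\E Z(y))^2$ for real $Z$. Taking $Z=e^{\ip fy}$ and $Z=\cos\ip fy$ gives $\E e^{2X}\ge(\E e^X)^4$ and $\E\cos2X\ge(\E\cos X)^4$. Applying these to $2^{-l}X$ and letting $l\to\infty$ proves the lower bounds in (ii).

Taking $Z=\ip fy\ip gy$ and $Z=\sin(\frac12\ip fy)\ip gy$ gives
\[
\Cov(X^2,\ip gx^2)\ge0\ge\Cov(\cos X,\ip gx^2).
\]
Differentiating in $A$ proves (iii).

For (iv), apply (iii) to the form $(1-\eps)Q(y)+\eps A(x)+s|y-Tx|^2$ as $s$ goes from $0$ to $\infty$. Then use $(1-\eps)Q\circ T+\eps A\le A$ and let $\eps\to0$.
\end{proof}

We refer to the consequence $2\pi\Var_AX\le A^{-1}(f)$ of (i) as \emph{Gaussian domination}.

\subsection{The dual chain.}
For $m\in\ell^2(\Z)$ and a bounded function $b\ge0$ on $[-\pi,\pi]$, let
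\[
\hat m(k)=\sum_xm_xe^{ikx},\qquad\cE_b(m)=\int_{-\pi}^\pi b(k)|\hat m(k)|^2\frac{dk}{2\pi}.
\]
The law of $\Psi_n$ is $\PP_{A_n}$, where $A_n$ is the restriction of $\cE_a$ to $\R^{\Lambda_n}$ and
\[
a(k)=\frac{2\beta}\pi\sum_{r\ge1}J(r)(1-\cos kr).
\]
We have $ck^2\le a(k)\le C|k|$. As $k\to0$, $a(k)\sim\beta c_J|k|$ if $\alpha=2$, $a(k)\sim\mathrm{const}\cdot|k|^{\alpha-1}$ if $2<\alpha<3$, and $a(k)\sim\frac{\beta c_J}\pi k^2\log\frac1{|k|}$ if $\alpha=3$. In these three cases
\[
\lambda_n:=n\,a(1/n)\sim(2\pi v_n)^{-1}.
\]
Let $q$ have law $\PP_{A_n^{-1}}$ on $\Z^{\Lambda_n}$, and put $R_n(h)=2\pi\Var\ip hq$. By Lemma \ref{l.RSD}(i), $0\le R_n\le A_n$ and
\begin{equation}\label{e.dual}
2\pi\big(\Var\ip f{\varphi_n}-\Var\ip f{\Psi_n}\big)=R_n(A_n^{-1}f).
\end{equation}

\begin{definition}
Let $I\subset\Z$ be a finite interval. A random vector $\xi\in\Z^I$ is \textbf{$b$-stiff on $I$} if $\xi=Tx$, with $x\sim\PP_A$ and $T$ an integer matrix, and if for every real $x$ there is $m\in\ell^2(\Z)$ with $\nabla m=Tx$ on $I$ and $\cE_b(m)\le A(x)$.
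\end{definition}

This property passes to subintervals. By Lemma \ref{l.RSD}(iv), if $\xi$ is $b$-stiff on $I$ and $Q$ is a positive definite form on $\R^I$, then
\begin{equation}\label{e.compare}
Q(\nabla m|_I)\le\cE_b(m)\ \text{ for all }m\in\ell^2\quad\Longrightarrow\quad\Var\ip g\xi\le\Var_Q\ip gy.
\end{equation}
Clearly $\nabla\Psi_n$ is $a$-stiff on every interval. Moreover,
\begin{equation}\label{e.astar}
q\text{ is $a^*$-stiff on }\Lambda_n,\qquad a^*(k):=\frac{|1-e^{ik}|^2}{a(k)}.
\end{equation}
Indeed, given $x\in\R^{\Lambda_n}$, let $h=A_n^{-1}x$ and $\hat m=a\hat h/(1-e^{ik})$. Then $m\in\ell^2$, $\nabla m=x$ on $\Lambda_n$, and $\cE_{a^*}(m)=A_n(h)=A_n^{-1}(x)$.

\subsection{Two criteria for invisibility.}
For functions $f,h$ on $[-1,1]$, put $f_n=\frac1nf(\cdot/n)$ and $h_n=h(\cdot/n)$ on $\Lambda_n$.

\begin{lemma}\label{l.crit}
Let $\alpha\in[2,3]$ and $f\in C([-1,1])$. Then $v_n^{-1}\Var\ip{f_n}{\varphi_n}\to V_\alpha(f)$. If $R_n(h_n)=o(\lambda_n)$ for every $h\in C_c^\infty(-1,1)$, then $v_n^{-1/2}\ip{f_n}{\Psi_n}$ converges in law to $\mathcal N(0,V_\alpha(f))$.
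\end{lemma}

\begin{proof}
Let $\cE$ be the quadratic form in \eqref{e.V}. For $g\in\R^{\Lambda_n}$,
\[
\frac{A_n(g)}{\lambda_n}=\int_{-\pi n}^{\pi n}\frac{a(k/n)}{a(1/n)}\Big|\frac1n\hat g(k/n)\Big|^2\frac{dk}{2\pi},
\]
and the ratio in the integral tends to $|k|^{\alpha-1}$. Dominated convergence gives $A_n(h_n)/\lambda_n\to\cE(h)$ for $h\in C_c^\infty(-1,1)$. Since
\[
\lambda_nA_n^{-1}(f_n)=\sup_g\{2\ip{f_n}g-A_n(g)/\lambda_n\},
\]
the lower limit of this quantity is at least $V_\alpha(f)$.

As $|\hat g|^2\le(2n+1)\|g\|^2$, the frequencies $|k|\le\frac1{2n}$ carry at most half of $\|g\|^2$. Therefore
\begin{equation}\label{e.poinc}
\|g\|^2/n\le CA_n(g)/\lambda_n.
\end{equation}
The maximisers, viewed as step functions of $x/n$, are thus bounded in $L^2$. A weak limit $g$ is supported in $[-1,1]$, and the Fourier transforms converge pointwise along the subsequence. By Fatou's lemma, the upper limit of the suprema is at most $2\int fg-\cE(g)$ for some such $g$. Dilating and mollifying $g$ shows that this is at most $V_\alpha(f)$. The first claim follows.

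Next, $R_n^{1/2}$ is a seminorm bounded by $A_n^{1/2}$, and
\[
\lambda_nA_n\big(A_n^{-1}f_n-h_n/\lambda_n\big)\longrightarrow V_\alpha(f)-\Big(2\int fh-\cE(h)\Big).
\]
The limit can be made arbitrarily small by the choice of $h$. Hence $\lambda_nR_n(A_n^{-1}f_n)\to0$. By \eqref{e.dual}, the two bounds on the Laplace transform in Lemma \ref{l.RSD}(ii) have the same Gaussian limit.
\end{proof}

Fix an even function $\theta\in C_c^\infty(-1,1)$ with $\theta(0)=1$, and let
\[
\ell_n(x)=\int_1^{n/20}\theta(x/s)\,\frac{ds}s.
\]
Note that $\|\nabla\ell_n\|^2+\|\ell_n\|^2/n\le C$.

\begin{lemma}\label{l.log}
Let $\alpha=2$ and $\kappa=\beta c_J$. Then $A_n(\ell_n)\sim\kappa\pi\log n$, $\Var\varphi_n(0)\sim\frac{\log n}{2\pi^2\kappa}$, and
\[
\frac{\Var\Psi_n(0)}{\Var\varphi_n(0)}=1-\frac{R_n(\ell_n)}{A_n(\ell_n)}+o(1).
\]
\end{lemma}

\begin{proof}
Poisson summation gives $\hat\ell_n(k)=\int_1^{n/20}\hat\theta(sk)\,ds+O(1)$. This is $O(n)$ for all $k$, and it equals $\pi/|k|+O(1+\frac1{nk^2})$ for $|k|\ge1/n$. So $A_n(\ell_n)\sim\kappa\pi\log n$. Since $\ell_n(0)\sim\log n$, we get $A_n^{-1}(\delta_0)\ge(1+o(1))\frac{\log n}{\kappa\pi}$.

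Conversely, by Cauchy--Schwarz and \eqref{e.poinc},
\[
|g(0)|\le\int|\hat g|\frac{dk}{2\pi}\le\Big[\Big(\int_{1/n\le|k|\le\pi}\frac{dk}{2\pi a(k)}\Big)^{1/2}+C\Big]A_n(g)^{1/2}.
\]
Hence $A_n^{-1}(\delta_0)\sim\frac{\log n}{\kappa\pi}$. Expanding the square now gives $A_n(A_n^{-1}\delta_0-\ell_n/\kappa\pi)=o(\log n)$. We conclude by \eqref{e.dual} and $R_n\le A_n$.
\end{proof}

\subsection{Integer Gaussians and the Szeg\H o kernel.}
Let $\Omega$ be a bordered Riemann surface which is conformally a plane domain bounded by analytic curves $\gamma_0,\dots,\gamma_N$. Write $\cD(U)=\int|\nabla U|^2$. For $m\in\R^{N+1}$, let $u_m$ be the harmonic function equal to $m_i$ on $\gamma_i$. The \textbf{solvable chain of $\Omega$} is the random vector $m\in\Z^{N+1}$ with $m_0=0$ and weights
\[
\exp\big(-\tfrac\pi2\cD(u_m)\big).
\]

Let $S$ and $L$ be the Szeg\H o and Garabedian kernels of $\Omega$, which transform as half-differentials. We use the following classical facts \cite{Bell}. For $z\in\Omega$, both $S(\cdot,z)$ and $L(\cdot,z)$ are holomorphic up to the boundary, except that $L(x,z)=\frac1{2\pi(x-z)}+O(x-z)$ near $z$. Among pairs with square-integrable boundary values, they are characterised by
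\begin{equation}\label{e.SL}
\overline{S(x,z)}\,|dx|=\tfrac1iL(x,z)\,dx\qquad\text{along }\partial\Omega.
\end{equation}
Finally, $2\pi S(z,z)$ is the maximum of $|F'(z)|$ over holomorphic functions $F$ on $\Omega$ with $|F|\le1$.

\begin{theorem}[Hejhal \cite{Hej}, Fay \cite{Fay}]\label{th.fay}
Let $G(x,z)\sim-\log|x-z|$ be the Dirichlet Green function of $\Omega$, and let $m$ be its solvable chain. Then
\begin{align*}
-L(x,z)^2&=\tfrac1{2\pi^2}\partial_x\partial_zG(x,z)+\E[\partial u_m(x)\,\partial u_m(z)],\\
-S(x,z)^2&=\tfrac1{2\pi^2}\partial_x\bar\partial_zG(x,z)+\E[\partial u_m(x)\,\bar\partial u_m(z)].
\end{align*}
\end{theorem}

Here is the translation from the language of theta functions. On the Schottky double, take as $a$-cycles the doubled cross-cuts from $\gamma_0$ to $\gamma_i$. The normalised differentials are the $\partial u_{\delta_i}$, and the period matrix is $\frac i2$ times the matrix of $m\mapsto\cD(u_m)$. The Hessian at $0$ of the logarithm of the theta function is thus $-4\pi^2\Cov(m_i,m_j)$. The theorem is \cite[Corollary 2.12]{Fay} at the zero characteristic, which is the characteristic of the classical Szeg\H o kernel (\cite{Hej}, \cite[Chapter VI]{Fay}; see also \cite[Proposition 4.5]{Sub}). In probabilistic form it is the two-fermion case of \cite[Theorem 1.1]{BIVW}, whose field is $\sqrt2\pi$ times ours.

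Since $G$ vanishes on the boundary, integration along a path $p$ from $\gamma_i$ to $\gamma_j$ avoiding $z$ gives
\begin{equation}\label{e.period}
\Cov\big(m_j-m_i,\partial u_m(z)\big)=-\int_pL(x,z)^2\,dx-\overline{\int_pS(x,z)^2\,dx}.
\end{equation}

\section{Proof of Theorem \ref{th.2} (the case $\alpha=2$)}

For $K>0$ let $b_K(k)=|k|/(1+K|k|)$. The next two estimates are proved in Sections \ref{s.weld} and \ref{s.crit}.

\begin{proposition}\label{p.super}
Let $b\ge\kappa b_K$ with $\kappa>1$. There are $c,C>0$, depending only on $\kappa$ and $K$, with the following property. Let $x\in\Z$ and $d\ge1$, and let $\xi$ be $b$-stiff on $[x-14d,x+14d]\cap\Z$. If $g$ is supported in $[x-d,x+d]$ and $|\nabla g|\le1/d$, then
\[
\Var\ip g\xi\le Ce^{-c\sqrt{\log d}}.
\]
\end{proposition}

\begin{proposition}\label{p.crit}
Let $b\ge b_K$. There are $\vartheta<1$ and $C$, depending only on $K$, such that if $N$ is large, $\xi$ is $b$-stiff on $\{1,\dots,N\}$ and $g$ is supported in $[N/3,2N/3]$, then
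\[
2\pi\Var\ip g\xi\le\vartheta\,\cE_{|k|}(g)+C\big(\|\nabla g\|^2+\|g\|^2/N\big).
\]
\end{proposition}

\noindent\emph{Proof of Theorem \ref{th.2}.}
Recall that $a(k)\sim(\beta/\beta_c)|k|$, so that $a^*(k)\sim(\beta_c/\beta)|k|$. Both symbols are bounded below away from $0$.

\smallskip
\textbf{Case $\beta<\beta_c$.} We have $a^*\ge\kappa b_K$ for some $\kappa>1$ and $K$, so Proposition \ref{p.super} applies to $q$ by \eqref{e.astar}. Any $h\in C_c^\infty(-1,1)$ is a finite sum of smooth functions, each supported in an interval whose $15$-fold enlargement lies in $(-1,1)$. Hence $R_n(h_n)\to0$, and Lemma \ref{l.crit} gives the scaling limit. By Minkowski's inequality,
\[
R_n(\ell_n)^{1/2}\le C\int_1^\infty e^{-c\sqrt{\log s}}\,\frac{ds}s<\infty.
\]
Lemma \ref{l.log} gives the variance at the origin.

\smallskip
\textbf{Case $\beta>\beta_c$.} Now $a\ge\kappa b_K$ for some $\kappa>1$ and $K$. Let $Y_l$ be the average of $\Psi_n$ over $\{y:|y-x|<2^l\}$. Then $Y_0=\Psi_n(x)$, and $Y_l\to0$ in $L^2$ as $l\to\infty$. Summing by parts, $Y_l-Y_{l+1}=\ip{g_l}{\nabla\Psi_n}$, where $g_l$ is supported within distance $2^{l+1}$ of $x$ and $|\nabla g_l|\le C2^{-l}$. Proposition \ref{p.super} gives
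\[
(\Var\Psi_n(x))^{1/2}\le C\sum_{l\ge0}e^{-c\sqrt l},
\]
uniformly in $n$ and $x$.

\smallskip
\textbf{Case $\beta=\beta_c$.} For $|k|\le\pi$ one has
\begin{equation}\label{e.series}
\sum_{r\ge1}\frac{1-\cos kr}{r^2}=\frac{\pi|k|}2-\frac{k^2}4.
\end{equation}
The hypothesis therefore gives $a(k)=|k|+O(k^2)$. So $1/a$ and $1/a^*$ both equal $1/|k|+O(1)$, and $a,a^*\ge b_K$ for some $K$.

Proposition \ref{p.crit} applied to $q$ and $g=\ell_n$ gives $R_n(\ell_n)\le(\vartheta+o(1))A_n(\ell_n)$. By Lemma \ref{l.log}, the lower limit of the ratio of variances is at least $1-\vartheta$.

For the upper limit, write $\Psi_n(0)=\ip g{\nabla\Psi_n}$ with $g(x)=1_{x\le0}\min(1,(2+x/n)_+)$. We have $|\hat g(k)|\le Cn$ and $|(1-e^{ik})\hat g(k)|=1+O(\frac1{n|k|})$. Hence $\cE_{|k|}(g)=\frac1\pi\log n+O(1)$. Proposition \ref{p.crit} on a window of length $20n$ gives $2\pi\Var\Psi_n(0)\le\frac\vartheta\pi\log n+O(1)$. So the upper limit is at most $\vartheta$.
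\qed

\section{A solvable chain on a welded sphere}\label{s.weld}

This section proves Proposition \ref{p.super}. Choose $N=4^j\in(7d,28d]$. After a translation, $\xi$ is $b$-stiff on $\{1,\dots,N\}$, the sequence $g=(g_e)$ is supported in $[N/3,2N/3]$, and $|\nabla g|\le28/N$.

\subsection{The surface.}
Let $\delta,r>0$ be small. An interval of \emph{generation $l$} is one of the form $[i4^{-l},(i+1)4^{-l})$ with $i\in\Z$. For $x\in[0,1)$ and $1\le l\le j$, let $\sigma_l(x)$ equal $0,1,-1,0$ when the $l$-th digit of $x$ in base $4$ is $0,1,2,3$ respectively. Let $\sigma_l(x)=0$ in all other cases. Since the two extreme digits give $0$, we have:
\begin{equation}\label{e.adj}
\parbox{0.8\textwidth}{on two adjacent intervals of generation $l$, the words $(\sigma_1,\dots,\sigma_l)$ differ in at most one letter.}
\end{equation}
Let $\mu_+$ be Lebesgue measure and $\mu_-=\prod_l(1+\delta\sigma_l)\,dx$. This is a truncation of a measure of Kahane \cite{Kah}. Put $\chi_\pm(x)=\int_0^xd\mu_\pm$. The map $\chi=\chi_-$ is the identity outside $[0,1]$ and is affine on each \emph{cell} $I_e=[\frac{e-1}N,\frac eN]$.

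\begin{lemma}\label{l.qs}
If $I,I'$ are adjacent intervals of equal length, then $\mu_-(I)\le(1+C\delta)\mu_-(I')$ with an absolute constant $C$. Also $\mu_-(I)\ge c|I|^2$ when $|I|\le1$.
\end{lemma}

\begin{proof}
Let $l\ge0$ be the largest integer with $2|I|\le4^{-l}$, or $l=0$ if there is none. Let $p_i=\prod_{i'\le i}(1+\delta\sigma_{i'})$. By \eqref{e.adj}, $p_l=(1+O(\delta))p$ on $I\cup I'$ for some constant $p\ge2^{-l}$. The function $p_{i+1}-p_i$ has mean zero on each interval of generation $i$. For $i\ge l$, its integral over $I$ is therefore $O(\delta(1+\delta)^{i-l}4^{-i}p)$. Summing over $i\ge l$ gives $\mu_-(I)=(1+O(\delta))p|I|$, and likewise for $I'$.
\end{proof}

Define the slits and the gaps by
\[
E_i=\Big[\frac{i-r}N,\frac{i+r}N\Big]\cap[0,1],\quad E=\bigcup_{i=0}^NE_i,\quad G_e=I_e\setminus E\quad(1\le e\le N),
\]
and let $G_0=(\R\cup\{\infty\})\setminus[0,1]$. Glue the upper and lower half-planes $\HH^\pm$ by identifying $x\in\partial\HH^+$ with $\chi(x)\in\partial\HH^-$ for every $x\notin E$. The gluing is affine on each gap. With square-root charts at the tips of the slits, we obtain a bordered Riemann surface $\Omega$ of genus $0$ with $N+1$ boundary components, one for each slit. By Koebe's theorem it is conformally a circle domain, so Theorem \ref{th.fay} applies.

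\subsection{Comparison of energies.}

\begin{lemma}\label{l.energy}
Given $K>0$, if $r$ is small enough then for all $m\in\ell^2(\Z)$,
\[
\tfrac12\cD(u_{(m_0,\dots,m_N)})\le(1+C\delta)\,\cE_{b_K}(m),
\]
where $C$ is absolute. For $\delta=0$ this holds for every integer $N$.
\end{lemma}

\begin{proof}
Suppose first that $\delta=0$, and rescale so that the slits are centred at the integers. Let $\hat p=\hat m/(1+K|k|)$ and $\Pi=\cE_{k^2}(p)$, so that $\|m-p\|^2=K^2\Pi$. Put
\[
U_0(x+iy)=\int_{-\pi}^\pi\hat p(k)e^{-ikx-|k||y|}\frac{dk}{2\pi}.
\]
Then $\frac12\cD(U_0)=\cE_{|k|}(p)$, and $U_0=p$ on $\Z$. Let $D_i$ be the disc of radius $\frac12$ around the integer $i$. Since $U_0$ is band-limited, Sobolev's inequality on half-discs gives $\sum_i\sup_{D_i}|\nabla U_0|^2\le C\Pi$. Hence $\sum_i\sup_{D_i}|m_i-U_0|^2\le C(1+K^2)\Pi$.

Let $\theta_i$ be the logarithmic cutoff equal to $1$ within distance $r$ of the site $i$ and to $0$ beyond distance $\sqrt r$. Then $\cD(\theta_i)=C/\log(1/r)$. The function $U_1=\sum_{i=0}^N\theta_i(m_i-U_0)$ thus satisfies
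\[
\cD(U_1)+\|U_1\|_{L^2(\R)}^2\le o(1)\,\Pi\qquad(r\to0),
\]
uniformly in $m$ and $N$. By Green's formula, $|\int\nabla U_0\cdot\nabla U_1|\le2\,\Pi^{1/2}\|U_1\|_{L^2(\R)}$. So $U=U_0+U_1$ equals $m_i$ on the $i$-th slit, and for small $r$,
\[
\tfrac12\cD(U)\le\cE_{|k|}(p)+K\Pi=\cE_{b_K}(m).
\]
Dirichlet's principle concludes the case $\delta=0$.

By the Beurling--Ahlfors theorem \cite{BA}, a $\varrho$-quasisymmetric homeomorphism of $\R$ has a $\varrho^2$-quasiconformal extension to the half-plane. By Lemma \ref{l.qs}, $\chi$ thus extends to a $(1+C\delta)$-quasiconformal map $\Xi$ of $\HH^-$. Scale $U$ back and replace it by $U\circ\Xi^{-1}$ on $\HH^-$. This gives a continuous function on $\Omega$ with the required boundary values and with energy at most $(1+C\delta)\cD(U)$.
\end{proof}

Fix $r$ as in the lemma, and fix $\delta>0$ with $1+C\delta\le\kappa$. From now on, constants depend only on $\delta$ and $r$. Let $m$ be the solvable chain of $\Omega$. By \eqref{e.compare}, it suffices to prove
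\begin{equation}\label{e.goal}
\Var X\le Ce^{-cM},\qquad X:=\sum_eg_e(m_e-m_{e-1}),\quad M:=\lfloor\sqrt j\rfloor.
\end{equation}
We also write $g$ for the continuous function on $\R$ that equals $g_e$ on $G_e$, vanishes on $G_0$, and is affine on each slit. It is $C$-Lipschitz and supported in $[\frac14,\frac34]$, and $X=\int g\,du_m$.

\subsection{Holomorphic multipliers.}
Cut $\{1,\dots,M^2\}$ into $M$ consecutive blocks of length $M$. Let $s_+(x)$ be the number of blocks over which $\sum_l\sigma_l(x)>\delta M/4$. Let $s_-=M-s_+$ be the number of the other blocks. On $[0,1]$, the $\sigma_l$ with $l\le j$ are i.i.d.\ with mean $0$ under $\mu_+$, and i.i.d.\ with mean $\delta/2$ under $\mu_-$. By Hoeffding's inequality,
\begin{equation}\label{e.rare}
\text{a given block counts for $s_\pm$ with $\mu_\pm$-probability at most }e^{-\delta^2M/32}.
\end{equation}
Fix a Lipschitz function $0\le\rho\le1$, equal to $1$ on $[\frac14,\frac34]$ and to $0$ outside $[0,1]$.

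\begin{lemma}\label{l.F}
Fix a sign $\pm$. Let $\phi\ge0$ be $1$-Lipschitz on $[0,M]$ with $\phi(0)=0$, and let $f=\rho\,\phi(s_\pm)$. There is a bounded holomorphic function $F$ on $\HH^\pm$ with
\[
|\Im F|\le C,\qquad|\Re F(\zeta)|\le C\log\Big(e+\frac1{|\Im\zeta|}\Big),
\]
such that, for almost every $x$,
\[
|F(\chi_\pm(x)\pm iy)-f(x)|\le C\qquad\text{for }0\le y\le\mu_\pm(I),
\]
where $I$ is the interval of generation $j$ containing $x$.
\end{lemma}

\begin{proof}
Let $I\subset[0,1]$ have generation $l\le j$. Let $s_I\le l$ be the number of blocks contained in $\{1,\dots,l\}$ that count for $s_\pm$ on $I$. By \eqref{e.rare}, the $\mu_\pm$-average over $I$ of $s_\pm-s_I\ge0$ is at most $1+Me^{-\delta^2M/32}\le C$.

Put $c_I=\rho(x_I)\phi(s_I)$ for some $x_I\in I$, and put $c_I=0$ for intervals outside $[0,1]$. The oscillation of $\rho$ on $I$ is $O(4^{-l})$. So the $\mu_\pm$-average of $|f-c_I|$ over $I$ is bounded, and for $l=j$ we even have $|f-c_I|\le C$ on $I$. By \eqref{e.adj}, $|c_I-c_{I'}|\le C$ for adjacent intervals of the same generation. In particular $\int f\,d\mu_\pm\le C$.

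An interval of length between $4^{-j}$ and $1$ is covered by two adjacent intervals of one generation, whose measures are comparable to its own by Lemma \ref{l.qs}. A shorter interval is covered by two intervals of generation $j$. For longer ones we use the $L^1$ bound. It follows that $\tilde f=f\circ\chi_\pm^{-1}$ has bounded norm in $\mathrm{BMO}(\R)$ and in $L^1(\R)$.

We use two standard facts \cite[Chapter VI]{Garn}. First, by the Fefferman--Stein decomposition, $\tilde f$ is the sum of a constant, a real function $f_1$, and the conjugate of a real function $f_2$, with $\|f_i\|_\infty\le C\|\tilde f\|_{\mathrm{BMO}}$. So there is a holomorphic $F$ with $|\Im F|\le C$ whose real part is the Poisson integral of $\tilde f-f_1$. Second, the Poisson integral of $\tilde f$ at $x\pm iy$ is within $C\|\tilde f\|_{\mathrm{BMO}}$ of the mean of $\tilde f$ over any interval of length $y$ containing $x$. Such a mean is $O(\log(e+1/y))$. For the last claim, take this interval inside $\chi_\pm(I)$.
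\end{proof}

We set
\[
w=\rho\min(s_+,s_-).
\]
The lemma applies to $w$ for \emph{both} signs, with $\phi(s)=\min(s,M-s)$.

\subsection{A weighted bound for positive differentials.}
Let $z\in\HH^+$ with $\Re z\in[\frac14,\frac34]$ and $t=\Im z\in[2/N,1]$. Near $z$ we use the coordinate $\zeta$ of $\HH^+$. Consider the meromorphic differentials
\[
\omega'=4\pi^2\big(L(\cdot,z)+S(\cdot,z)\big)^2,\qquad\omega''=-4\pi^2\big(L(\cdot,z)-S(\cdot,z)\big)^2,
\]
and let $\omega$ be either of them. By \eqref{e.SL}, $\omega/i\ge0$ along $\partial\Omega$. The only pole of $\omega$ is at $z$, with principal part
\[
\pm\frac{d\zeta}{(\zeta-z)^2}+\frac{c_z\,d\zeta}{\zeta-z},\qquad0\le c_z=4\pi S(z,z)\le\frac1t.
\]
The last bound follows from the extremal property of $S$ and the Schwarz lemma in $\HH^+$.

Write $\omega=\omega_\pm\,d\zeta$ on $\HH^\pm$. Put $B_+=\big(\frac{\zeta-z}{\zeta-\bar z}\big)^2$ and $B_-=1$. The functions $\omega_\pm$ are $O(|\zeta|^{-2})$ at infinity and have at most inverse square-root singularities at the tips. So $B_\pm\omega_\pm$ belongs to the Hardy space $H^1(\HH^\pm)$. Define finite complex measures on $\R$ by
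\[
\nu_\pm=\omega_\pm(\chi_\pm(x))\,d\chi_\pm(x),\qquad\nu=|\nu_+|+|\nu_-|.
\]
We have $\nu_+=\nu_-$ off $E$, and $\nu_\pm=\pm i|\nu_\pm|$ on $E$. Thus
\begin{equation}\label{e.jump}
\nu_+-\nu_-=i\,1_E\,\nu,\qquad\Re\nu_+=\Re\nu_-,\qquad1_E\Re\nu_\pm=0.
\end{equation}

\begin{lemma}\label{l.weight}
We have $\nu(\R)\le C/t$. Moreover there is $\eps_0>0$, depending only on $\delta$ and $r$, such that $\int e^{\eps w}\,d\nu\le Ct^{-2}$ for $0\le\eps\le\eps_0$.
\end{lemma}

\begin{proof}
Let $W=e^{\eps w}$ with $0\le\eps\le1$. Let $F_\pm$ be given by Lemma \ref{l.F} for $f=w$. The constants below do not depend on $\eps$.

\smallskip
\textbf{Step 1: one cell.} Let $\Sigma$ be the rectangle $(0,1)\times(-1,1)$ slit along $(0,r]$ and $[1-r,1)$. We claim that for every $\eta>0$ there is $C_\eta$ such that
\begin{equation}\label{e.cell}
\int_r^{1-r}|\psi|\le\eta\iint_\Sigma|\psi/d\zeta|+C_\eta\int_{\text{slits}}|\psi|
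\end{equation}
for every holomorphic differential $\psi$ on $\Sigma$ which is imaginary along the slits. The last integral is over both sides.

Otherwise there is a sequence for which the left side is $1$, the area integral is bounded, and the last integral tends to $0$. These differentials extend by reflection to the double of $\Sigma$ across the slits. There they are locally bounded, by the mean value property. Near a tip, in the square-root chart, the area integral is the integral of the modulus against a weight vanishing only at the tip, which suffices by the maximum principle. A subsequence converges locally uniformly. Its limit vanishes along the slits, so it is zero. This is impossible, since the closed gap is compact in the double.

\smallskip
\textbf{Step 2: from the slits to the gaps.} The square above $I_e$ and the square below $\chi(I_e)$ form a copy of $\Sigma$ in $\Omega$, through affine maps. On these squares $|B_\pm|\ge\frac19$, because $t\ge2/N$. By Lemma \ref{l.F}, $|e^{\eps F_\pm}|$ is comparable on them to any value of $W$ on $I_e$.

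Apply \eqref{e.cell} to $\omega$, multiply by that value and sum over $e$. The area terms add up to at most
\[
C\sum_\pm\int_\R\sup_{y>0}\big|(B_\pm\omega_\pm e^{\eps F_\pm})(x\pm iy)\big|\,dx\le C\int_\R W\,d\nu,
\]
by the maximal theorem in $H^1$. Hence, for every $\eta>0$,
\begin{equation}\label{e.apriori}
\int_{[0,1]}W\,d\nu\le C_\eta\int_EW\,d\nu+\eta\int_\R W\,d\nu.
\end{equation}

\smallskip
\textbf{Step 3: the unweighted bound.} The set $\HH^+\cup G_0\cup\HH^-\subset\Omega$ is the sphere slit along $[0,1]$. Map it to the unit disc so that $G_0$ becomes a diameter. The image of $z$ stays at distance at least $c$ from this diameter. Remove the pole of $\omega$ with the square of a Blaschke factor. The Fej\'er--Riesz inequality $\int_{-1}^1|\Phi|\le\frac12\int_{|\zeta|=1}|\Phi|$, valid for $\Phi\in H^1$ \cite[Theorem 3.13]{Dur}, then gives $\nu(G_0)\le C\nu([0,1])$.

With \eqref{e.apriori} at $\eps=0$ and $\eta$ small, we get $\nu(\R)\le C\nu(E)$. The residue theorem gives $\nu_+(\R)=2\pi ic_z$ and $\nu_-(\R)=0$. So $\nu(E)=2\pi c_z$ by \eqref{e.jump}, and $\nu(\R)\le C/t$. Since $W=1$ on $G_0$, \eqref{e.apriori} now yields
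\begin{equation}\label{e.ap2}
\int_\R W\,d\nu\le C\int_EW\,d\nu+C/t.
\end{equation}

\smallskip
\textbf{Step 4: the weight.} By the residue theorem,
\[
\int_\R\omega_+e^{\eps F_+}=2\pi i\big(c_z\pm\eps F_+'(z)\big)e^{\eps F_+(z)},\qquad\int_\R\omega_-e^{\eps F_-}=0.
\]
Since $\Im F_+$ is bounded, $|F'_+(z)|\le C/t$. So the first integral is $O(t^{-1-C\eps})$, which is $O(t^{-2})$ for small $\eps$. On the real line, $e^{\eps F_\pm\circ\chi_\pm}=(1+O(\eps))W$. Subtracting the two identities and using \eqref{e.jump}, we find
\[
\int_EW\,d\nu\le C\eps\int_\R W\,d\nu+Ct^{-2}.
\]
For small $\eps$, this and \eqref{e.ap2} prove the lemma.
\end{proof}

\subsection{Cancellation along the line.}

\begin{lemma}\label{l.cancel}
We have $\big|\Re\int g\,d\nu_+\big|\le Ct^{-2}e^{-cM}$.
\end{lemma}

\begin{proof}
Now let $F_\pm$ be given by Lemma \ref{l.F} for $f=\rho s_\pm$. Fix $\eps\in(0,\eps_0]$ with $\eps|\Im F_\pm|\le\pi/2$, and let
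\[
\Theta(s)=\frac1{1+e^{-\eps(s-M/2)}}.
\]
In the strip $\eps|\Im s|\le\pi/2$ we have
\[
|\Theta(s)|\le\min\big(1,e^{\eps(\Re s-M/2)}\big),\qquad|\Theta'(s)|\le e^{-\eps|\Re s-M/2|}.
\]
Since $\Theta(s_+)+\Theta(s_-)=1$, \eqref{e.jump} gives
\[
\Re\int g\,d\nu_+=\sum_\pm\Re\int g\,\Theta(s_\pm)\,d\nu_\pm.
\]
On the support of $g$ we have $F_\pm\circ\chi_\pm=s_\pm+O(1)$ and $|s_\pm-M/2|=M/2-w$. Replacing $\Theta(s_\pm)$ by $\Theta(F_\pm\circ\chi_\pm)$ therefore costs at most
\[
Ce^{-\eps M/2}\int e^{\eps w}\,d\nu\le Ct^{-2}e^{-\eps M/2}.
\]

It remains to bound $\int_\R g_\pm\Phi_\pm$, where
\[
g_\pm=(g\circ\chi_\pm^{-1})/B_\pm,\qquad\Phi_\pm=B_\pm\omega_\pm\Theta(F_\pm).
\]
The functions $B_\pm\omega_\pm$ and $\Phi_\pm$ have $H^1$ norm at most $C/t$. The function $g_\pm$ is bounded, and by Lemma \ref{l.qs} it is $\frac12$-H\"older with constant $C/t$. Let $P_\tau$ be convolution with the Poisson kernel at height $\tau\le1$. Then
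\[
\int g_\pm\Phi_\pm=\int(g_\pm-P_\tau g_\pm)\Phi_\pm+\int g_\pm(x)\Phi_\pm(x\pm i\tau)\,dx.
\]
The first term is at most $Ct^{-2}\tau^{1/2}$. At height $\tau$ we have $|\Theta(F_\pm)|\le Ce^{-\eps M/2}\tau^{-C\eps}$, so the second term is at most $Ct^{-1}e^{-\eps M/2}\tau^{-C\eps}$. Take $\tau=e^{-M/(4C)}$.
\end{proof}

\subsection{Proof of Proposition \ref{p.super}.}
Let $\partial_1$ be the horizontal derivative in $\HH^+$, so that $\partial_1u_m=2\Re\partial u_m$. We have $\omega'-\omega''=8\pi^2(L^2+S^2)$. Apply \eqref{e.period} along each gap and use \eqref{e.jump}. This gives
\[
\Cov\big(X,\partial_1u_m(z)\big)=-\frac1{4\pi^2}\Re\int g\,d(\nu_+'-\nu_+''),
\]
where $\nu_+'$ and $\nu_+''$ correspond to $\omega'$ and $\omega''$. Put
\[
Y=\int g(x)\,\partial_1u_m(x+it)\,dx=\int P_tg\,du_m.
\]
Lemma \ref{l.cancel} shows that $|\Cov(X,Y)|\le Ct^{-2}e^{-cM}$, and we may assume $c\le1$.

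On the other hand, Cauchy--Schwarz in Fourier variables gives, for every real $m$,
\[
|X-Y|^2\le C\,\cD(u_m)\int_\R|k|(1-e^{-t|k|})^2|\hat g(k)|^2\,dk\le Ct\,\|g'\|_{L^2}^2\,\cD(u_m).
\]
By Gaussian domination, $\Var(X-Y)\le Ct$. Hence
\[
\Var X=\Cov(X,Y)+\Cov(X,X-Y)\le Ct^{-2}e^{-cM}+C\sqrt{t\Var X}.
\]
The choice $t=e^{-cM/3}\ge2/N$ proves \eqref{e.goal}. \qed

\section{The critical point}\label{s.crit}

We prove Proposition \ref{p.crit}. Take $\delta=0$ and $r$ as in Lemma \ref{l.energy}, and rescale so that $E=[0,N]\cap(\Z+[-r,r])$. Then $\Omega$ is the complement of $E$ in the sphere. By \eqref{e.compare}, it suffices to treat the increments $\xi_e=m_e-m_{e-1}$ of its solvable chain.

For such a domain the kernels are elementary \cite{Bar}. With $\Gamma(\zeta)=\exp\big(\frac14\int_E\frac{dy}{y-\zeta}\big)$,
\[
L(x,z)=\frac{\Gamma(x)/\Gamma(z)+\Gamma(z)/\Gamma(x)}{4\pi(x-z)},\qquad S(x,z)=\frac{\Gamma(x)/\Gamma(\bar z)-\Gamma(\bar z)/\Gamma(x)}{4\pi(x-\bar z)}.
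\]
Indeed, \eqref{e.SL} holds because $\Gamma$ has argument $\pm\pi/4$ on the two sides of $E$.

Let $\xi_0=m_0-m_N$ be the increment across $G_0$. Integrating \eqref{e.period} over a second gap gives, for $e\ne e'$,
\[
c_{ee'}:=-\Cov(\xi_e,\xi_{e'})=\frac1{4\pi^2}\int_{G_e}\int_{G_{e'}}\Big(\frac{\Gamma^2(x)}{\Gamma^2(y)}+\frac{\Gamma^2(y)}{\Gamma^2(x)}\Big)\frac{dx\,dy}{(x-y)^2}.
\]
Since $\sum_{e=0}^N\xi_e=0$ and $g_0=0$,
\begin{equation}\label{e.dirform}
\Var\ip g\xi=\frac12\sum_{e\ne e'}c_{ee'}(g_e-g_{e'})^2.
\end{equation}

The periodic analogue of $\Gamma^2$ is $\Gamma_\infty^2(\zeta)=\big(\sin\pi(\zeta-r)/\sin\pi(\zeta+r)\big)^{1/2}$. The functions $\Gamma_\infty^{\pm2}$ are real on the gaps and imaginary on the slits, and they tend to $e^{\pm i\pi r}$ at $+i\infty$. Averaging over a period, we obtain
\[
\int_{G_e}\Gamma_\infty^{\pm2}=\cos\pi r\qquad(1\le e\le N).
\]
The function $\log(\Gamma/\Gamma_\infty)$ is, up to a constant factor, the Cauchy integral of the missing slits. It vanishes at $N/2$ by symmetry, and its derivative is $O(1/N)$ on $[N/5,4N/5]$.

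Fix a small $\eta>0$ and let $e\in[N/3,2N/3]$. The preceding facts give
\[
c_{ee'}\le\frac{(1+C\eta)\cos^2\pi r}{2\pi^2(e-e')^2}\quad\text{if }\eta^{-1}\le|e-e'|\le\eta N,
\]
and $c_{ee'}\le C$ if $|e-e'|<\eta^{-1}$. For the remaining gaps, including $G_0$, we use Poisson's formula:
\[
\int_{\R\setminus E}\frac{N\,\Gamma^{\pm2}(y)}{(y-N/2)^2+N^2}\,dy=\pi\Re\Gamma^{\pm2}\big(\tfrac N2+iN\big)\le C.
\]
It shows that $\sum_{e':|e-e'|>\eta N}c_{ee'}\le C_\eta/N$.

By \eqref{e.series}, $\sum_{e\ne e'}(g_e-g_{e'})^2/(e-e')^2\le2\pi\cE_{|k|}(g)$. Inserting these bounds in \eqref{e.dirform}, we get
\[
2\pi\Var\ip g\xi\le(1+C\eta)\cos^2(\pi r)\,\cE_{|k|}(g)+C_\eta\big(\|\nabla g\|^2+\|g\|^2/N\big).
\]
The first coefficient is less than $1$ when $\eta$ is small. \qed

\section{Proof of Theorems \ref{th.3} and \ref{th.sharp} (the case $\alpha>2$)}

\subsection{Bounded susceptibility at all temperatures.}

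\begin{proposition}\label{p.hier}
Let $b(k)\ge c_0|k|^{1-\gamma}$ with $c_0>0$ and $\gamma\in(0,1)$. There is $C=C(c_0,\gamma)$ such that, if $\xi$ is $b$-stiff on $\{1,\dots,2^j-1\}$ and $g$ is supported in this interval, then $\Var\ip g\xi\le C\|\nabla g\|^2$.
\end{proposition}

\begin{proof}
Let $I\subset\{0,\dots,2^j-1\}$ be a dyadic interval of length $2^l\ge2$. Write $\Delta_I(m)$ for the average of $m$ on the left half of $I$ minus its average on the right half. Put
\[
H_j(m)=\sum_{l=1}^j\ \sum_{|I|=2^l}K_l\,\Delta_I(m)^2,\qquad K_l=c_12^{\gamma l}.
\]
The form $\sum_{x<y}(y-x)^{\gamma-2}(m_x-m_y)^2$ has symbol comparable to $|k|^{1-\gamma}$. Each pair $x<y$ is split by exactly one dyadic interval. So Jensen's inequality gives $H_j\le\pi\cE_b$ for $c_1$ small.

By \eqref{e.compare}, we may take $\xi=\nabla m$, where $m$ has weights $e^{-H_j}$ on $\Z^{2^j}$ modulo integer constants. Write $\E_j$ for this law. The average $\bar m$ of $m$ is well defined modulo $1$.

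\smallskip
\textbf{Step 1: $\E_j\cos2\pi\bar m\to1$.} The difference $\bar m-m_0$ is a sum of terms $\pm\Delta_I/2$, one for each level. As $\sum_l1/K_l<\infty$, its variance is bounded by Gaussian domination. By Lemma \ref{l.RSD}(ii), the coefficients $\beta_j(k)=\E_j\cos2\pi k\bar m$ lie in $[0,1]$, and $\beta_j(1)\ge c$ uniformly in $j$.

Fix $P=2^p$, and take $j$ so large that $K_{j+1}\ge P$. Cut a configuration of size $2^{j+p}$ into $P$ blocks of size $2^j$, with averages $x_1,\dots,x_P$. The form $H_{j+p}$ dominates the sum of the forms $H_j$ of the blocks and of $\sum_i(x_i-\bar m)^2$. By Lemma \ref{l.RSD}(iii), passing to this smaller form decreases $\E\cos2\pi\bar m$. Adding to $\bar m$ an independent $\mathcal N(0,\frac1{2P})$ variable decreases it further.

Call the resulting variable $t$. Jointly with $t$, the interaction between the blocks is $\prod_ie^{-(x_i-t)^2}$. So $t$ modulo $1$ has density proportional to $F_j(t)^P$, where
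\[
F_j(t)=1+2\sum_{k\ge1}\beta_j(k)e^{-\pi^2k^2}\cos2\pi kt.
\]
Uniformly in $j$, we have $1\le F_j(0)\le C$ and
\[
c(1-\cos2\pi t)\le F_j(0)-F_j(t)\le Ct^2.
\]
The density thus concentrates at $0$ as $P\to\infty$, uniformly in $j$. This proves the claim.

\smallskip
\textbf{Step 2: a contraction.} Let $s\in[-\frac12,\frac12]$ represent $\bar m$ modulo $1$ at level $l$, with a fair sign in case of a tie. Put $y_l=\E s^2$. Suppose that two blocks of level $l$ are joined with coupling $K\ge1$. The joint weight of two independent copies $s,s'$ and of the relative shift $u\in\Z$ is $e^{-K\Delta^2}$, where $\Delta=s-s'+u$.

The term $u=0$ shows that the total weight is at least $1-2Ky_l$. For $u=0$ the new average is $(s+s')/2$, and by symmetry $\E(s\pm s')^2=2y_l$. The event $\min(|s|,|s'|)>\frac14$ has probability at most $(16y_l)^2$. Off this event, $|\Delta|\ge|u|/4$ for $u\ne0$. Hence, if $2Ky_l<1$,
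\begin{equation}\label{e.rec}
y_{l+1}\le\frac{\frac12y_l+Cy_l^2+Ce^{-K/20}}{1-2Ky_l},\qquad\E\Delta^2\le\frac{2y_l+Cy_l^2+Ce^{-K/20}}{1-2Ky_l}.
\end{equation}

Let $\eps$ be small. By Step 1, there is $j_0$ such that $y_{j_0}\le\eps$ and $K_{j_0+i+1}\ge\eps^{-1/2}(i+1)$ for all $i\ge0$. Lower these couplings to $\eps^{-1/2}(i+1)$, and put $z_i=2^iy_{j_0+i}/\eps$ in the resulting model. As long as $z_i\le2$, \eqref{e.rec} gives
\[
z_{i+1}\le\frac{z_i+C\eps2^{-i}}{1-4\eps^{1/2}(i+1)2^{-i}}.
\]
Since $z_0\le1$, for small $\eps$ we get $z_i\le2$ for all $i$. The second inequality in \eqref{e.rec} then gives $\E\Delta^2\le C2^{-l}$ at the levels $l>j_0$.

Lowering couplings and discarding the sites outside $I$ can only increase the variance of $\Delta_I$, by Lemma \ref{l.RSD}(iv). For the levels $l\le j_0$ we use Gaussian domination. In the original model we thus have $\E_j\Delta_I^2\le C/|I|$ for every $I$.

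\smallskip
\textbf{Step 3: conclusion.} Let $I\ne I'$ with $|I|\le|I'|$. Exchanging the two halves of $I$ preserves $H_j$ and $\Delta_{I'}$, and it changes the sign of $\Delta_I$. So the $\Delta_I$ are uncorrelated.

We have $\ip g{\nabla m}=\ip fm$ with $f_x=g_x-g_{x+1}$, and $f$ has mean zero. The Haar expansion gives $\ip fm=\sum_I\frac{|I|}4\Delta_I(f)\Delta_I(m)$. Therefore
\[
\Var\ip fm\le C\sum_I|I|\,\Delta_I(f)^2=4C\|\nabla g\|^2.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{th.sharp}.}
By \eqref{e.dual}, we must show that
\begin{equation}\label{e.two}
c\|\nabla h\|^2\le R_n(h)\le C\|\nabla h\|^2\qquad(h\in\R^{\Lambda_n}).
\end{equation}
With $\gamma=\min(\alpha-2,\frac12)$ we have $a\le C|k|^{1+\gamma}$, and so $a^*\ge c|k|^{1-\gamma}$. Use a partition of unity to write $h$ as a bounded number of pieces, each supported in a subinterval of $\Lambda_n$ with $2^j-1\asymp n$ sites. By Poincar\'e's inequality, each piece has gradient norm at most $C\|\nabla h\|$. The upper bound follows from \eqref{e.astar} and Proposition \ref{p.hier}.

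For the lower bound, $a\ge ck^2$ implies that $A_n^{-1}(\nabla m|_{\Lambda_n})\le C\|m\|^2$ for $m\in\R^{\{-n-1,\dots,n\}}$. Let $m$ have law $\PP_{C\,\mathrm{Id}}$, so that its entries are i.i.d. Lemma \ref{l.RSD}(iv) gives
\[
R_n(h)\ge2\pi\Var\ip h{\nabla m}=c\|\nabla h\|^2.
\]
If $\alpha>3$, then $a\le Ck^2$. So $R_n\ge c'A_n$, which is the last claim. \qed

\subsection{Proof of Theorem \ref{th.3}.}
For $h\in C_c^\infty(-1,1)$, \eqref{e.two} gives $R_n(h_n)\le C/n$. This is $o(\lambda_n)$, because $a(k)/k^2\to\infty$ as $k\to0$ when $\alpha\le3$. Lemma \ref{l.crit} identifies all subsequential limits as $B^\alpha$.

For tightness, let $d=|x-y|\le2n+2$. By Lemma \ref{l.RSD}(ii) and Cauchy--Schwarz, $\Psi_n(x)-\Psi_n(y)$ is sub-Gaussian with variance parameter at most
\[
\int_{-\pi}^\pi\frac{|1-e^{ikd}|^2}{4\pi^2a(k)}\,dk\le\frac C{d\,a(1/d)}\le Cv_n\Big(\frac dn\Big)^{(\alpha-2)/2}.
\]
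The same holds for $\varphi_n$. Both fields vanish at $n+1$, so Kolmogorov's criterion gives tightness in $C([-1,1])$. The sub-Gaussian bound also gives convergence of the variances at the origin. \qed

\section{Concluding remarks and open problems}

\begin{remark}
The Laplace transform of the sine-Gordon chain with potential $-\lambda\sum_x\cos(2\pi\phi_x)$ lies between those of $\Psi_n$ and $\varphi_n$, by Ginibre's inequality \cite[Proposition 2.3]{Gar}. The scaling limits in Theorems \ref{th.2}(1) and \ref{th.3} therefore hold for that chain too, for every $\lambda\ge0$.
\end{remark}

\begin{OP}
At $\alpha=2$ and $\beta=\beta_c$, we only bound the ratio of variances away from $0$ and $1$, and only under the extra hypothesis of Theorem \ref{th.2}(3). Does the ratio converge, and what is the scaling limit? The factor $\cos^2\pi r$ in Section \ref{s.crit} suggests that the answer depends on the short-range couplings.
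\end{OP}

\begin{OP}
Find the optimal rate in Proposition \ref{p.super}. We expect a negative power of $d$.
\end{OP}

\begin{thebibliography}{CvELR24}

\bibitem[Bar77]{Bar} W.~H. Barker. Kernel functions on domains with hyperelliptic double. \emph{Trans. Amer. Math. Soc.} 231 (1977), 339--347.

\bibitem[BIVW23]{BIVW} B.~Bayraktaroglu, K.~Izyurov, T.~Virtanen and C.~Webb. Bosonization of primary fields for the critical Ising model on multiply connected planar domains. arXiv:2312.02960.

\bibitem[Bel16]{Bell} S.~R. Bell. \emph{The Cauchy transform, potential theory and conformal mapping}. Second edition, CRC Press, 2016.

\bibitem[BA56]{BA} A.~Beurling and L.~Ahlfors. The boundary correspondence under quasiconformal mappings. \emph{Acta Math.} 96 (1956), 125--142.

\bibitem[BCGJ89]{BCGJ} C.~J. Bishop, L.~Carleson, J.~B. Garnett and P.~W. Jones. Harmonic measures supported on curves. \emph{Pacific J. Math.} 138 (1989), 233--236.

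\bibitem[BW63]{BW} A.~Browder and J.~Wermer. Some algebras of functions on an arc. \emph{J. Math. Mech.} 12 (1963), 119--130.

\bibitem[Bul84]{Bul} S.~A. Bulgadaev. Phase diagram of a dissipative quantum system. \emph{JETP Lett.} 39 (1984).

\bibitem[CKLM94]{CKLM} C.~G. Callan, I.~R. Klebanov, A.~W.~W. Ludwig and J.~M. Maldacena. Exact solution of a boundary conformal field theory. \emph{Nuclear Phys. B} 422 (1994), 417--448.

\bibitem[CDFL26]{CDFL} C.~Chalhoub, P.~Dario, C.~Faipeur and A.~Le Ny. Delocalisation and scaling limit for the disordered long-range Discrete Gaussian Chain. arXiv:2609.18786.

\bibitem[CDL24]{CDL} L.~Coquille, P.~Dario and A.~Le Ny. Quantitative delocalisation for the Gaussian and $q$-SOS long-range chains. arXiv:2412.15782.

\bibitem[CvELR24]{CvELR} L.~Coquille, A.~C.~D. van Enter, A.~Le Ny and W.~M. Ruszel. Absence of shift-invariant Gibbs states (delocalisation) for one-dimensional $\mathbb Z$-valued fields with long-range interactions. arXiv:2401.17722.

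\bibitem[Dur70]{Dur} P.~L. Duren. \emph{Theory of $H^p$ spaces}. Academic Press, 1970.

\bibitem[Dys69]{Dys} F.~J. Dyson. Existence of a phase-transition in a one-dimensional Ising ferromagnet. \emph{Comm. Math. Phys.} 12 (1969), 91--107.

\bibitem[Fay73]{Fay} J.~D. Fay. \emph{Theta functions on Riemann surfaces}. Lecture Notes in Math. 352, Springer, 1973.

\bibitem[FZ91]{FZ} J.~Fr\"ohlich and B.~Zegarlinski. The phase transition in the discrete Gaussian chain with $1/r^2$ interaction energy. \emph{J. Stat. Phys.} 63 (1991), 455--485.

\bibitem[Gar23]{Gar} C.~Garban. Invisibility of the integers for the discrete Gaussian chain via a Caffarelli--Silvestre extension of the discrete fractional Laplacian. arXiv:2312.04536.

\bibitem[Garn07]{Garn} J.~B. Garnett. \emph{Bounded analytic functions}. Revised edition, Springer, 2007.

\bibitem[Hej72]{Hej} D.~A. Hejhal. \emph{Theta functions, kernel functions, and Abelian integrals}. Mem. Amer. Math. Soc. 129, 1972.

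\bibitem[Kah69]{Kah} J.-P. Kahane. Trois notes sur les ensembles parfaits lin\'eaires. \emph{Enseign. Math.} 15 (1969), 185--192.

\bibitem[KH82]{KH} K.~H. Kjaer and H.~J. Hilhorst. The discrete Gaussian chain with $1/r^n$ interactions: exact results. \emph{J. Stat. Phys.} 28 (1982), 621--632.

\bibitem[PBM26]{PBM} N.~Paris, O.~Bouverot-Dupuis and C.~Mora. A discrete realization of the boundary sine-Gordon model and the Schmid transition. arXiv:2611.14637.

\bibitem[PT94]{PT} J.~Polchinski and L.~Thorlacius. Free fermion representation of a boundary conformal field theory. \emph{Phys. Rev. D} 50 (1994), R622--R626.

\bibitem[RSD17]{RSD} O.~Regev and N.~Stephens-Davidowitz. An inequality for Gaussians on lattices. \emph{SIAM J. Discrete Math.} 31 (2017), 749--757.

\bibitem[Sch83]{Sch} A.~Schmid. Diffusion and localization in a dissipative quantum system. \emph{Phys. Rev. Lett.} 51 (1983), 1506--1509.

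\bibitem[SH83]{SH} J.~Slurink and H.~J. Hilhorst. Roughening behavior of a one-dimensional crystal surface with inverse square potential. \emph{Physica A} 120 (1983), 627--634.

\bibitem[Sub26]{Sub} \emph{Subadditivity of analytic capacity}. Preprint, arXiv:2612.12389.

\end{thebibliography}

\end{document}
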